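\documentclass[reqno,tbtags,oneside]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ithm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Mon}{\mathcal M}
\newcommand{\Coc}{\mathcal C}
\newcommand{\X}{\mathcal X}
\newcommand{\di}{\mathrm d}
\newcommand{\dw}{\mathbf d_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\defeq}{\coloneqq}
\newcommand{\pair}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Dimension-free locality of Brenier maps]{Dimension-free locality of Brenier maps and the Monge problem for some stationary random fields}
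\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Brenier map between two uniformly log-concave Gibbs measures with summable interactions is local, uniformly in the number of variables. Its Jacobian decays away from the diagonal, and each component is determined, up to a small error, by the marginals of the two measures near the corresponding site. The interactions need not be small. Polynomial and stretched exponential rates are inherited without loss, and for Markov fields on an arbitrary graph we find the optimal exponential rate. It follows that the components of the map can be estimated from a number of samples independent of the dimension, and that the optimal stationary coupling of two such fields on $\Z^d$ is unique and induced by a bi-Lipschitz conjugacy of the shifts. The proof combines self-controlled sequences, used by Redaelli for infinite-dimensional Nash systems, with a version of Caffarelli's contraction theorem for inner products unrelated to the transport cost.
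\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Monge--Amp\`ere equation
\begin{equation}\label{MA}
\log\det D^2\varphi(x)=W(D\varphi(x))-V(x),\qquad x\in\R^I,
\end{equation}
for a large finite set $I$, and the limit of its solutions as $I$ exhausts $\Z^d$.

The data are two \emph{potentials} $V$ and $W$, normalised so that $\mu=e^{-V}$ and $\nu=e^{-W}$ are probability measures. The unknown is the convex function $\varphi$. We read \eqref{MA} as saying that $T\defeq D\varphi$ pushes $\mu$ forward to $\nu$. Whenever $\mu$ is absolutely continuous, there is a $\mu$-a.e.\ unique gradient of a convex function with this property \cite{Bre,McC}. It is called the \emph{Brenier map}, and it solves the optimal transport problem with cost $|x-y|^2$.

Coordinates of vectors and terms of sequences carry upper indices, $x^J$ is the restriction of $x$ to $J\subset I$, and $D_j$ is the derivative in $x^j$. We write $\mu_J,\nu_J$ for the marginals on $\R^J$ and $T_J$ for the Brenier map between them. Convolution on $\Z^d$ is denoted by $\star$.

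\smallskip

Think of $I$ as a set of sites, and of $\mu$ and $\nu$ as Gibbs measures whose interactions $D^2_{jk}V$ and $D^2_{jk}W$ are small when $j$ and $k$ are far apart. The problem we address is whether the optimal map is then local too. Is $D_jT^i$ small for distant $i$ and $j$, with bounds that do not deteriorate as $I$ grows? Can $T^i$ be computed from the two measures near $i$ alone?

The classical regularity theory for \eqref{MA} has constants that depend on the dimension. The main dimension-free result is Caffarelli's contraction theorem \cite{Caf}: if $D^2V\le\Lambda$ and $D^2W\ge\lambda>0$, then $D^2\varphi\le\sqrt{\Lambda/\lambda}$. It has entropic proofs \cite{CP,FGP} and anisotropic versions \cite{CP,GS,Val}. These bound $D^2\varphi$ as a quadratic form, which does not make its off-diagonal entries decay. When both measures are Gaussian, $DT$ is an explicit function of two matrices, and the question belongs to the theory of matrices with off-diagonal decay \cite{Bas,BG,DMS,Jaf}. Beyond that case, locality is known for objects obtained by integrating a single measure, such as correlations \cite{HS}, triangular maps \cite{SBM} and scores along the Ornstein--Uhlenbeck flow \cite{GLMRT}. We know of no corresponding result for the Brenier map.

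The question underlies two others. The first is the estimation of $T$ from samples, whose cost grows exponentially with the dimension under smoothness assumptions alone \cite{HR}. Better rates are available if one postulates a structure for $T$ itself \cite{DNP}, whereas a model usually prescribes the structure of $\mu$ and $\nu$.

The second is the Monge problem for stationary random fields. The theory of optimal maps on Wiener space \cite{FU} needs a finite total cost, which distinct stationary fields never have. One minimises instead the cost per site among stationary couplings, obtaining the quadratic version of Ornstein's distance \cite{GNS}. R\"uschendorf and Sei \cite{RS} exhibited classes of maps that are optimal between a given process and its image. Kolesnikov and Zaev \cite{KZ} studied the existence of an optimal map between prescribed marginals. Using entropy estimates, they constructed a measurable one between certain Gibbs measures on $\R^\Z$ and a Gaussian product measure.

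\smallskip

Our starting point comes from differential games. Building on \cite{CR}, Redaelli \cite{Red} solves an infinite-dimensional Nash system by bounding the derivatives of its finite-dimensional approximations index by index. The bounds are expressed through a summable sequence that is \emph{self-controlled}, meaning that $\gamma\star\gamma\le c\gamma$. Sums over intermediate sites then reproduce the same bounds, the dimension drops out, and one can pass to the limit. We carry this idea over to \eqref{MA}. The following statement collects the main points of Theorems~\ref{thm:loc} and~\ref{thm:monge}.

\begin{ithm}
Let $\lambda>0$ and let $\beta\in\ell^1(\Z^d)$ be even and nonnegative. There is a summable self-controlled sequence $\gamma$, depending only on $\lambda$ and $\beta$, with the following property. If $I\subset\Z^d$ is finite and both $U=V$ and $U=W$ satisfy
\begin{equation}\label{H}
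U\in C^{1,1}(\R^I),\qquad D^2U\ge\lambda,\qquad |D^2_{jk}U|\le\beta^{j-k}\quad\text{a.e., for all }j,k\in I,
\end{equation}
then, for $i\in J\subset I$ and $j\in I$,
\[
\norm{D_jT^i}_\infty\le\gamma^{i-j},\qquad
\norm{T^i-T^i_J}_{L^2(\mu)}\le\sum_{k\in I\setminus J}\gamma^{i-k}.
\]
If $\beta$ is subexponential, $\gamma$ is a multiple of $\beta$. If $\beta$ has finite support, $\gamma$ decays exponentially.

Two stationary $(\lambda,\beta)$-Gibbs fields on $\Z^d$ have a unique optimal stationary coupling. It is induced by a bi-Lipschitz bijection of $\{x:\sum_k\gamma^k|x^k|<\infty\}$ that commutes with the shifts.
\end{ithm}

Subexponential sequences and $(\lambda,\beta)$-Gibbs fields are introduced in Definitions~\ref{def:sc} and~\ref{def:gibbs}. The former include the multiples of $(1+|k|)^{-s}$ for every $s>d$. For Markov fields on an arbitrary graph, with Hessians between $\lambda$ and $\kappa\lambda$, Theorem~\ref{thm:graph} gives the rate $(\sqrt\kappa-1)/(\sqrt\kappa+1)$ per unit of distance. This is the rate found in \cite{DMS} for inverses of band matrices, and it is optimal here too. The consequence for estimation is Corollary~\ref{cor:stat}.

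The linear estimates of \cite{Red} cannot be applied directly. They require $D_kA^{ij}=0$ for the diffusion matrix $A$ unless $i=j=k$, while the linearisation of \eqref{MA} has $A=(D^2\varphi)^{-1}$. Nor is there a short time horizon to supply a small parameter. We therefore encode the index-by-index bounds in a family of inner products, whose weights are ratios of sequences that control their convolution with $\beta$ (Proposition~\ref{prop:weights}). We then prove that Caffarelli's theorem, together with a stability estimate, holds in \emph{any} inner product for which $DV$ and $DW$ are suitably monotone, although the cost remains Euclidean (Corollary~\ref{cor:brenier}). This rests on the identity in Lemma~\ref{lem:id}, which is valid for all inner products at once. Given that identity, the constants are computed by the entropic bootstrap of Chewi and Pooladian \cite{CP}. The use of weighted norms to prove off-diagonal decay goes back to Combes and Thomas \cite{CT}.

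We do not treat non-convex potentials. Some assumption excluding phase coexistence is necessary, as explained in Remark~\ref{rmk:last}.

\section{Weighted classes of monotone maps on \texorpdfstring{$\R^I$}{RI}}\label{sec:weights}

This section fixes the classes of maps and the weights in which the estimates will be written. The set $I$ is always finite.

\begin{defn}
A potential $U\in C^{1,1}(\R^I)$ is \emph{regular} if $\lambda\le D^2U\le\Lambda$ a.e.\ for some $0<\lambda\le\Lambda<\infty$. We denote by $e^{-U}$ the associated probability measure, whatever the normalisation of $U$.
\end{defn}

\begin{rmk}\label{rmk:std}
We will use three standard facts about such a potential.
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item The covariance matrix of $e^{-U}$ is at most $\lambda^{-1}$ \cite{BL}.
\item If $X\sim e^{-U}$, then $X^J$ has a regular potential $U_J$ with the same constants, and $D_kU_J(X^J)=\E[D_kU(X)\mid X^J]$ for $k\in J$. The lower bound on $D^2U_J$ follows from Pr\'ekopa's theorem, and the upper bound from the fact that integrals of log-convex functions are log-convex.
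\item If $D^2U$ lies a.e.\ in a compact convex set of matrices, then for all $x,\tilde x$ there is $M$ in that set with $DU(x)-DU(\tilde x)=M(x-\tilde x)$. To see this, mollify, average over the segment and pass to the limit.
\end{enumerate}
\end{rmk}

For a symmetric positive definite matrix $w$, put $\pair xy_w\defeq x\cdot wy$ and $|x|_w^2\defeq\pair xx_w$. A \emph{weight} is a vector in $(0,\infty)^I$, identified with a diagonal matrix.

\begin{defn}
Let $F\colon\R^I\to\R^I$ and $a,b>0$. We write $F\in\Mon_w(a)$ if
\[
\pair{F(x)-F(\tilde x)}{x-\tilde x}_w\ge a\,|x-\tilde x|_w^2\qquad\forall\,x,\tilde x,
\]
and $F\in\Coc_w(b)$ if
\[
\pair{F(x)-F(\tilde x)}{x-\tilde x}_w\ge b^{-1}|F(x)-F(\tilde x)|_w^2\qquad\forall\,x,\tilde x.
\]
\end{defn}

\begin{rmk}\label{rmk:classes}
These are the usual strong monotonicity and cocoercivity conditions. Maps in $\Coc_w(b)$ are $b$-Lipschitz for $|\cdot|_w$. A map in $\Mon_w(a)$ that is $L$-Lipschitz for $|\cdot|_w$ belongs to $\Coc_w(L^2/a)$. If $\lambda\le D^2U\le\Lambda$, then $DU\in\Mon_1(\lambda)\cap\Coc_1(\Lambda)$, where $w=1$ is the Euclidean product.
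\end{rmk}

For a sequence $\beta$ on $\Z^d$, let $\beta_{>R}$ equal $\beta$ on $\{|k|>R\}$ and $0$ elsewhere.

\begin{defn}\label{def:sc}
A sequence $\beta\in\ell^1(\Z^d)$ is \emph{self-controlled} if it is positive and even, and $\beta\star\beta\le c\beta$ for some $c$. It is \emph{subexponential} (cf.\ \cite{CNW}) if, in addition,
\[
\lim_{|k|\to\infty}\frac{\beta^{k+l}}{\beta^k}=1\quad\forall\,l\in\Z^d,
\qquad
\lim_{R\to\infty}\sup_k\frac{(\beta_{>R}\star\beta_{>R})^k}{\beta^k}=0.
\]
\end{defn}

\begin{ex}
The sequences $(1+|k|)^{-s}$, with $s>d$, and $\exp(-|k|^\theta)$, with $0<\theta<1$, are subexponential. Indeed, for $|l|\le|k-l|$ the ratio $\beta^l\beta^{k-l}/\beta^k$ is at most $2^s(1+|l|)^{-s}$ in the first case and $\exp(-(1-\theta)|l|^\theta)$ in the second. Both bounds are summable in $l$.
\end{ex}

The next lemma makes the constant in the convolution inequality small for the tail of $\beta$. This will replace any smallness assumption on the data.

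\begin{lem}\label{lem:sigma}
Let $\beta\in\ell^1(\Z^d)$ be even and nonnegative, and let $\eta>0$. There are $R\ge1$ and a positive even $\sigma\in\ell^1(\Z^d)$ such that $\norm{\beta_{>R}}_1\le\eta$ and
\begin{equation}\label{sigma}
\beta_{>R}\star\sigma\le\eta\sigma,\qquad
\sigma^{k+l}\le(1+\eta)\sigma^k\quad\text{for all }k\text{ and all }|l|\le R.
\end{equation}
Moreover, there is a self-controlled $\bar\sigma\ge\sigma+\beta$. One can take $\bar\sigma=2\beta$ if $\beta$ is subexponential, and $\bar\sigma$ exponentially decaying if $\beta$ has finite support.
\end{lem}

\begin{proof}
Choose $R$ with $\norm{\beta_{>R}}_1\le\eta/2$, let $\delta\defeq R^{-1}\log(1+\eta)$, and set
\[
\sigma\defeq e^{-\delta|\cdot|}\star\sum_{m\ge0}(\beta_{>R}/\eta)^{\star m}.
\]
This sequence is summable and satisfies \eqref{sigma}. With $p\defeq(\sigma+\beta)/\norm{\sigma+\beta}_1$, take for $\bar\sigma$ a multiple of $\sum_{m\ge1}m^{-2}p^{\star m}$. It is self-controlled because $\sum_{0<l<m}l^{-2}(m-l)^{-2}\le14\,m^{-2}$.

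If $\beta$ has finite support, choose $R$ with $\beta_{>R}=0$. Then $\sigma=e^{-\delta|\cdot|}$, and a multiple of $(1+|k|)^{-d-1}e^{-\delta|k|/2}$ serves as $\bar\sigma$.

If $\beta$ is subexponential, choose $R$ so that also $\beta_{>R}\star\beta_{>R}\le\frac\eta2\beta$, and let instead $\sigma\defeq\beta\wedge\delta$ with $\delta>0$ small. Outside a finite set $E$ of indices $k$, the second inequality in \eqref{sigma} holds for $\beta$, hence for $\sigma$. It holds on $E$ as soon as $\delta\le\min_E\beta$. Next, $\beta_{>R}\star\sigma\le\eta\delta$, and
\[
(\beta_{>R}\star\sigma)^k\le\frac\eta2\beta^k+\delta\sum_{|l|\le R}\beta^{k-l}
\le\Bigl(\frac\eta2+\frac{c\,\delta}{\min_{|l|\le R}\beta^l}\Bigr)\beta^k\le\eta\beta^k
\]
for small $\delta$. These two bounds give the first inequality in \eqref{sigma}.
\end{proof}

Given $\lambda$ and $\beta$, let $\Lambda\defeq\norm\beta_1$. Condition \eqref{H} implies $\lambda\le D^2U\le\Lambda$. From now on, $\sigma$ and $\bar\sigma$ are the sequences of Lemma~\ref{lem:sigma} for $\eta\defeq\lambda/(2\Lambda+4)$. Vectors indexed by $I\subset\Z^d$ are extended by zero.

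\begin{prop}\label{prop:weights}
Let $I\subset\Z^d$, and let $\mathcal W$ be the set of the weights
\[
w^k=\frac{\sigma^{k-i}}{(\sigma\star f)^k}\quad(k\in I),\qquad\text{where }i\in I,\ f\in[0,\infty)^I\setminus\{0\}.
\]
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item If $U$ satisfies \eqref{H}, then $DU\in\Mon_w(\lambda/2)\cap\Coc_w(8\Lambda^2/\lambda)$ for all $w\in\mathcal W$.
\item If $u,f\in[0,\infty)^I$ satisfy $|u|_w\le A|f|_w$ for all $w\in\mathcal W$, then
\[
u^i\le\frac A{\sigma^0}\,(\sigma\star f)^i\qquad\forall\,i\in I.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) Write $w=g/h$, with $g\defeq\sigma^{\,\cdot\,-i}$ and $h\defeq\sigma\star f$. Both sequences inherit \eqref{sigma}. Let $M\ge\lambda$ be a symmetric matrix with $|M^{kl}|\le\beta^{k-l}$. Split it as $M_0+M_1$, where $M_1$ contains the entries with $|k-l|>R$. By the Cauchy--Schwarz inequality,
\[
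|M_1\xi|_w^2\le\sum_k\frac{g^k}{h^k}\,(\beta_{>R}\star h)^k\sum_l\beta_{>R}^{k-l}\frac{|\xi^l|^2}{h^l}
\le\eta\sum_l(\beta_{>R}\star g)^l\,\frac{|\xi^l|^2}{h^l}\le\eta^2|\xi|_w^2.
\]
With $S\defeq\sqrt w$ and $\norm\cdot$ the Euclidean operator norm, this says $\norm{SM_1S^{-1}}\le\eta$. Also $\norm{M_1}\le\eta$. For $|k-l|\le R$ we have $|\sqrt{w^k/w^l}-1|\le\eta$, so $\norm{SM_0S^{-1}-M_0}\le\eta\Lambda$. Altogether,
\[
\norm{SMS^{-1}-M}\le\eta(\Lambda+2)=\lambda/2 .
\]
Hence $\pair{M\xi}\xi_w\ge\frac\lambda2|\xi|_w^2$ and $|M\xi|_w\le2\Lambda|\xi|_w$. Remarks~\ref{rmk:std}(iii) and~\ref{rmk:classes} give the claim.

(ii) We may assume $f\ne0$. Use the weight built from $i$ and this same $f$. Since $h\ge\sigma^0f$,
\[
\frac{\sigma^0}{h^i}(u^i)^2\le|u|_w^2\le A^2\sum_k\sigma^{k-i}\frac{(f^k)^2}{h^k}\le\frac{A^2}{\sigma^0}\,h^i.\qedhere
\]
\end{proof}

We also need two known properties of Lipschitz Brenier maps; for the second, cf.\ \cite{Gig}. Let $\mathcal S_L$ be the set of $L$-Lipschitz gradients of convex functions on the Euclidean space under consideration.

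\begin{lem}\label{lem:brenier}
Let $X$ be a square-integrable random vector with law $\mu$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item Suppose that $\mu$ has a positive density, $X_n\to X$ in $L^2$, $T_n\in\mathcal S_L$, and the law of $T_n(X_n)$ tends weakly to $\nu$. Then the Brenier map $T$ from $\mu$ to $\nu$ belongs to $\mathcal S_L$, $T_n\to T$ locally uniformly, and $T_n(X_n)\to T(X)$ in $L^2$.
\item If $T\in\mathcal S_L$ and $Y$ has the law of $T(X)$, then
\[
L^{-1}\E|Y-T(X)|^2\le2\,\E[X\cdot(T(X)-Y)]=\E|X-Y|^2-\E|X-T(X)|^2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) By tightness $T_n(0)$ is bounded, so $(T_n)$ is precompact for locally uniform convergence. Every limit point lies in $\mathcal S_L$ and pushes $\mu$ to $\nu$, so it is the continuous version of $T$. The last claim follows from the Lipschitz bound and dominated convergence.

(ii) Let $T=D\varphi$. Testing the supremum that defines $\varphi^*(y)$ at $x+(y-T(x))/L$ gives
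\[
\varphi(x)+\varphi^*(y)-x\cdot y\ge\frac1{2L}|y-T(x)|^2.
\]
Take expectations and use $\E\varphi^*(Y)=\E\varphi^*(T(X))=\E[X\cdot T(X)-\varphi(X)]$.
\end{proof}

\section{A priori estimates on the Schr\"odinger system}\label{sec:apriori}

No decay is assumed in this section, and $w$ is any symmetric positive definite matrix. The basic tool is the classical synchronous coupling of two Langevin diffusions. What matters for us is that it does not depend on $w$.

\begin{lem}\label{lem:coupling}
Let $U,\tilde U$ be regular. There is a coupling $(Y,\tilde Y)$ of $e^{-U}$ and $e^{-\tilde U}$ such that
\begin{equation}\label{coupling}
\E\pair{DU(Y)-D\tilde U(\tilde Y)}{Y-\tilde Y}_w=0\qquad\text{for every }w.
\end{equation}
If $DU$ and $D\tilde U$ depend continuously, for the uniform distance, on a parameter in a metric space, then the law of $(Y,\tilde Y)$ is a Borel function of that parameter.
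\end{lem}

\begin{proof}
With a single Brownian motion $B$, consider
\[
\di Y_t=-DU(Y_t)\,\di t+\sqrt2\,\di B_t,\qquad
\di\tilde Y_t=-D\tilde U(\tilde Y_t)\,\di t+\sqrt2\,\di B_t.
\]
The drift of the pair is Lipschitz and strictly dissipative, so its semigroup contracts the quadratic Wasserstein distance $\dw$ at an exponential rate. Thus it has a unique invariant law with finite second moments, whose marginals must be $e^{-U}$ and $e^{-\tilde U}$. The noise cancels in the difference, so
\[
|Y_1-\tilde Y_1|_w^2-|Y_0-\tilde Y_0|_w^2=-2\int_0^1\pair{DU(Y_t)-D\tilde U(\tilde Y_t)}{Y_t-\tilde Y_t}_w\,\di t.
\]
Taking expectations under the invariant law proves \eqref{coupling}. That law is the limit as $t\to\infty$ of the law of the pair started at the origin. The latter is continuous in the parameter by Gronwall's lemma, which gives measurability.
\end{proof}

Let $V,W$ be regular, with Hessians between $\lambda$ and $\Lambda$, and fix $\eps>0$. For any two measures with finite second moments there are measurable real functions $\varphi=\varphi_\eps$ and $\psi=\psi_\eps$ such that
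\[
\pi(\di x,\di y)\defeq e^{(x\cdot y-\varphi(x)-\psi(y))/\eps}\,\mu(\di x)\,\nu(\di y)
\]
is a coupling of $\mu$ and $\nu$ (see, e.g., \cite{NW}). Equivalently, they solve a.e.\ the \emph{Schr\"odinger system}
\[
\varphi(x)=\eps\log\int e^{(x\cdot y-\psi(y))/\eps}\,\nu(\di y),\qquad
\psi(y)=\eps\log\int e^{(x\cdot y-\varphi(x))/\eps}\,\mu(\di x).
\]
The right-hand sides are convex and a.e.\ finite, hence finite everywhere. Being logarithms of Laplace transforms, they are smooth. We take them as the definition of $\varphi$ and $\psi$, and we set
\[
\Phi\defeq\varphi+\eps V,\qquad\Psi\defeq\psi+\eps W.
\]

The conditional law $\pi(\di y\mid x)$ has the potential $(\Psi(y)-x\cdot y)/\eps$, whose Hessian is at least $\lambda$. Its mean is $D\varphi(x)$ and its covariance is $\eps D^2\varphi(x)$. Therefore $D^2\varphi\le(\eps\lambda)^{-1}$ by \cite{BL}, and likewise for $\psi$. In particular, $\Phi$ and $\Psi$ are regular. An integration by parts now gives, for $Y\sim\pi(\cdot\mid x)$ and $X\sim\pi(\cdot\mid y)$,
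\begin{equation}\label{means}
\E Y=D\varphi(x),\quad\E D\Psi(Y)=x,\qquad\E X=D\psi(y),\quad\E D\Phi(X)=y.
\end{equation}

Consider a second pair of regular potentials $\tilde V,\tilde W$, and mark the associated objects with a tilde. For $f\in\{V,W,\varphi,\psi,\Phi,\Psi\}$ and $\mathbf x=(x,\tilde x)$, write
\[
[f]_w(\mathbf x)\defeq\pair{Df(x)-D\tilde f(\tilde x)}{x-\tilde x}_w.
\]
Let $P(\mathbf x,\cdot)$ be the coupling of $\pi(\cdot\mid x)$ and $\tilde\pi(\cdot\mid\tilde x)$ given by Lemma~\ref{lem:coupling}. Let $Q(\mathbf y,\cdot)$ be that of $\pi(\cdot\mid y)$ and $\tilde\pi(\cdot\mid\tilde y)$. Starting from a square-integrable pair $\mathbf X_0=(X_0,\tilde X_0)$, apply $P$ and $Q$ alternately to obtain a Markov chain
\[
\mathbf X_0,\ \mathbf Y_0,\ \mathbf X_1,\ \mathbf Y_1,\ \dots
\]
All its terms are square-integrable, since the conditional laws have Lipschitz means and bounded covariances.

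\begin{lem}\label{lem:id}
For every $w$,
\begin{equation}\label{onestep}
[\varphi]_w=P[\Psi]_w,\qquad[\psi]_w=Q[\Phi]_w,
\end{equation}
and consequently
\begin{equation}\label{identity}
\E[\varphi]_w(\mathbf X_0)=\E[\varphi]_w(\mathbf X_n)+\eps\sum_{k=0}^{n-1}\bigl(\E[W]_w(\mathbf Y_k)+\E[V]_w(\mathbf X_{k+1})\bigr).
\end{equation}
\end{lem}

\begin{proof}
For $(Y,\tilde Y)\sim P(\mathbf x,\cdot)$, equality \eqref{coupling} reads
\[
\E\pair{D\Psi(Y)-D\tilde\Psi(\tilde Y)}{Y-\tilde Y}_w=\pair{x-\tilde x}{\E Y-\E\tilde Y}_w.
\]
By \eqref{means} and the symmetry of $w$, the right-hand side is $[\varphi]_w(\mathbf x)$. The second equality in \eqref{onestep} is symmetric to the first. Iterating the two gives \eqref{identity}.
\end{proof}

\begin{prop}\label{prop:contr}
If $DV\in\Coc_w(b)$ and $DW\in\Mon_w(a)$, then $D\varphi_\eps\in\Coc_w(\sqrt{b/a})$ for every $\eps>0$.
\end{prop}

\begin{proof}
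Take $\tilde V=V$ and $\tilde W=W$, with the same $\varphi$ and $\psi$. Write $\Delta F(\mathbf x)\defeq F(x)-F(\tilde x)$.

\emph{Monotonicity.} Let $\mathbf X_0=\mathbf x$ be deterministic. For $w=1$ all the terms in \eqref{identity} are nonnegative, by convexity, and $[V]_1(\mathbf X_k)\ge\lambda|X_k-\tilde X_k|^2$. Hence $\sum_k\E|X_k-\tilde X_k|^2<\infty$. As $D\varphi$ is Lipschitz, $\E[\varphi]_w(\mathbf X_n)\to0$ for the given $w$ as well. Since $[V]_w,[W]_w\ge0$, identity \eqref{identity} yields $[\varphi]_w\ge0$. Exchanging the roles of the two measures, $[\psi]_w\ge0$.

\emph{Bootstrap.} Let $s\ge0$ be the largest number such that $[\psi]_w(\mathbf y)\ge s|y-\tilde y|_w^2$ for all $\mathbf y$, and put $r\defeq s+\eps a$. Then $D\Psi\in\Mon_w(r)$. By \eqref{onestep}, Jensen's inequality and \eqref{means},
\begin{equation}\label{boot}
[\varphi]_w\ge r\,|\Delta D\varphi|_w^2.
\end{equation}
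By the assumption on $V$ and the Cauchy--Schwarz inequality,
\[
[\Phi]_w\ge r|\Delta D\varphi|_w^2+\frac\eps b|\Delta DV|_w^2\ge\frac{|\Delta D\Phi|_w^2}{r^{-1}+\eps b}.
\]
Using again \eqref{onestep}, Jensen's inequality and \eqref{means}, we get
\[
[\psi]_w(\mathbf y)\ge\frac{|y-\tilde y|_w^2}{r^{-1}+\eps b}.
\]
The maximality of $s$ gives $(r-\eps a)(1+\eps br)\ge r$, that is, $br^2\ge a+\eps abr$. Thus $r\ge\sqrt{a/b}$, and \eqref{boot} is the claim.
\end{proof}

The same identity compares two different transport problems. Only one of them has to be adapted to $w$.

\begin{prop}\label{prop:stab}
Let $DV\in\Mon_w(a)\cap\Coc_w(b)$ and $DW\in\Mon_w(a)$. For any regular $\tilde V,\tilde W$, set
\[
\mathcal I_w\defeq\int|DV-D\tilde V|_w^2\,\di\tilde\mu+\int|DW-D\tilde W|_w^2\,\di\tilde\nu.
\]
Then, for every $\eps>0$,
\[
\int|D\varphi_\eps-D\tilde\varphi_\eps|_w^2\,\di\tilde\mu\le\frac{a+b}{a^3}\,\mathcal I_w.
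\]
\end{prop}

\begin{proof}
Start the chain from $\mu\otimes\tilde\mu$. Then each $\mathbf X_k$ is a coupling of $\mu,\tilde\mu$, and each $\mathbf Y_k$ is a coupling of $\nu,\tilde\nu$. The expectations in \eqref{identity} are therefore bounded uniformly in the time index. Dividing by $n$, we find
\[
\frac1n\sum_{k=0}^{n-1}\bigl(\E[V]_w(\mathbf X_k)+\E[W]_w(\mathbf Y_k)\bigr)\longrightarrow0.
\]
By monotonicity and Young's inequality,
\[
[V]_w(\mathbf x)\ge\frac a2|x-\tilde x|_w^2-\frac1{2a}|DV(\tilde x)-D\tilde V(\tilde x)|_w^2,
\]
and similarly for $W$. Hence
\[
e_k\defeq\E|X_k-\tilde X_k|_w^2+\E|Y_k-\tilde Y_k|_w^2
\quad\text{satisfies}\quad\liminf_{k\to\infty}e_k\le a^{-2}\mathcal I_w.
\]
On the other hand, by \eqref{means},
\[
D\varphi(\tilde X_k)-D\tilde\varphi(\tilde X_k)=\E[Y_k-\tilde Y_k\mid\mathbf X_k]+D\varphi(\tilde X_k)-D\varphi(X_k).
\]
By Proposition~\ref{prop:contr}, the mean square of the right-hand side in the norm $|\cdot|_w$ is at most $(1+b/a)e_k$. Since $\tilde X_k\sim\tilde\mu$ for all $k$, the claim follows.
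\end{proof}

\begin{cor}\label{cor:brenier}
Let $T$ be the Brenier map associated with regular potentials $V,W$. If $DV\in\Coc_w(b)$ and $DW\in\Mon_w(a)$, then
\begin{equation}\label{wlip}
|T(x)-T(\tilde x)|_w\le\sqrt{b/a}\;|x-\tilde x|_w\qquad\forall\,x,\tilde x.
\end{equation}
If also $DV\in\Mon_w(a)$, and $\tilde T$ is associated with any regular $\tilde V,\tilde W$, then
\begin{equation}\label{wstab}
\int|T-\tilde T|_w^2\,\di\tilde\mu\le\frac{a+b}{a^3}\,\mathcal I_w.
\end{equation}
\end{cor}

\begin{proof}
Proposition~\ref{prop:contr} with $w=1$ gives $D\varphi_\eps\in\mathcal S_L$ for $L=\sqrt{\Lambda/\lambda}$. If $(X,Y)\sim\pi$, then
\[
\E|Y-D\varphi_\eps(X)|^2=\eps\,\E\operatorname{tr}D^2\varphi_\eps(X)\le\eps L\,\#I.
\]
So the law of $D\varphi_\eps(X)$ tends to $\nu$ as $\eps\to0$. By Lemma~\ref{lem:brenier}(i), $D\varphi_\eps\to T$ locally uniformly, and likewise $D\tilde\varphi_\eps\to\tilde T$. Pass to the limit in Propositions~\ref{prop:contr} and~\ref{prop:stab}, using Fatou's lemma for the latter.
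\end{proof}

\section{Locality for the Brenier map}\label{sec:loc}

We now combine Corollary~\ref{cor:brenier} with the weights of Section~\ref{sec:weights}. Part (b) below plays for optimal maps the role that Dobrushin's comparison theorem plays for Gibbs measures.

\begin{thm}\label{thm:loc}
Let $\lambda>0$ and let $\beta\in\ell^1(\Z^d)$ be even and nonnegative. There is a self-controlled $\gamma\ge\beta$, depending only on $\lambda$ and $\beta$, such that the following holds for all finite $I\subset\Z^d$, all $V,W$ satisfying \eqref{H} and all $i\in I$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2em]
\item For all $x,\tilde x\in\R^I$,
\[
|T^i(x)-T^i(\tilde x)|\le\sum_{j\in I}\gamma^{i-j}|x^j-\tilde x^j|.
\]
\item For all regular $\tilde V,\tilde W$,
\[
\norm{T^i-\tilde T^i}_{L^2(\tilde\mu)}\le\sum_{j\in I}\gamma^{i-j}\bigl(\norm{D_j(V-\tilde V)}_{L^2(\tilde\mu)}+\norm{D_j(W-\tilde W)}_{L^2(\tilde\nu)}\bigr).
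\]
\item For all $J\subset I$ containing $i$,
\[
\norm{T^i-T_J^i}_{L^2(\mu)}\le\sum_{j\in I\setminus J}\gamma^{i-j}.
\]
\end{enumerate}
If $\beta$ is subexponential, $\gamma$ is a multiple of $\beta$. If $\beta$ has finite support, $\gamma$ decays exponentially.
\end{thm}

\begin{proof}
We prove each estimate with $C\bar\sigma$ in place of $\gamma$, where $C$ depends only on $\lambda$ and $\beta$. By Lemma~\ref{lem:sigma}, a large multiple of $\bar\sigma$ then has all the stated properties.

By Proposition~\ref{prop:weights}(i), estimates \eqref{wlip} and \eqref{wstab} hold for all $w\in\mathcal W$, with $a=\lambda/2$ and $b=8\Lambda^2/\lambda$. To obtain (a), apply Proposition~\ref{prop:weights}(ii) with $u^k=|T^k(x)-T^k(\tilde x)|$ and $f^k=|x^k-\tilde x^k|$. To obtain (b), apply it with
\[
u^k=\norm{T^k-\tilde T^k}_{L^2(\tilde\mu)},\qquad
f^k=\norm{D_k(V-\tilde V)}_{L^2(\tilde\mu)}+\norm{D_k(W-\tilde W)}_{L^2(\tilde\nu)}.
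\]

For (c), we may assume that $K\defeq I\setminus J$ is nonempty. Choose $\tilde\mu=\mu_J\otimes\mu_K$ and $\tilde\nu=\nu_J\otimes\nu_K$. These measures have regular potentials, and $\tilde T=(T_J,T_K)$. Let $X,X'$ be independent with law $\mu$, and let $Z$ agree with $X$ on $J$ and with $X'$ on $K$. Then $Z\sim\tilde\mu$, and $\norm{Z^l-X^l}_{L^2}\le\sqrt{2/\lambda}$ for $l\in K$, by Remark~\ref{rmk:std}(i).

For $k\in J$, Remark~\ref{rmk:std}(ii) gives $D_k\tilde V(Z)=\E[D_kV(X)\mid Z]$. Therefore
\[
\norm{D_k(V-\tilde V)}_{L^2(\tilde\mu)}\le\norm{D_kV(Z)-D_kV(X)}_{L^2}\le\sqrt{2/\lambda}\,\sum_{l\in K}\beta^{k-l}.
\]
For $k\in K$, the same argument with $X'$ gives the bound $\sqrt{2/\lambda}\,\Lambda$. These estimates hold for $W$ too, so $f\le C(\beta\star\mathbf 1_K+\mathbf 1_K)$. Since $\beta\le\bar\sigma$ and $\bar\sigma$ is self-controlled, (b) yields
\[
\norm{T^i(Z)-T_J^i(X^J)}_{L^2}\le C(\bar\sigma\star\mathbf 1_K)^i.
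\]
By (a), the same bound holds for $\norm{T^i(X)-T^i(Z)}_{L^2}$. This proves (c).
\end{proof}

For interactions of finite range, the lattice can be replaced by any graph, with no condition on its degrees or its growth.

\begin{thm}\label{thm:graph}
Let $I$ be the vertex set of a finite graph. Let $V,W\in C^{1,1}(\R^I)$ have Hessians between $\lambda$ and $\kappa\lambda$, where $\lambda>0$ and $\kappa>1$. Suppose that $D^2_{jk}V=D^2_{jk}W=0$ whenever $\operatorname{dist}(j,k)>1$. If $A,B\subset I$ are at distance at least $n\ge1$, and $x,\tilde x$ agree outside $B$, then
\[
|T^A(x)-T^A(\tilde x)|\le22\sqrt\kappa\,(n+1)\,q^n\,|x-\tilde x|,\qquad q\defeq\frac{\sqrt\kappa-1}{\sqrt\kappa+1}.
\]
\end{thm}

\begin{proof}
Let $t\defeq\frac n{(n+1)q}$, so that $t^{-n}\le e\,q^n$. If $t<1$, the claim follows from $T\in\mathcal S_{\sqrt\kappa}$. Assume $t\ge1$, and put
\[
m\defeq\frac{\kappa+1}2\lambda,\qquad r\defeq\frac{\kappa-1}2\lambda,\qquad s\defeq\frac{t+t^{-1}}2.
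\]
Since $m=\frac r2(q+q^{-1})$, the number $a\defeq m-rs=\frac r2(q^{-1}-t)(1-q/t)$ is positive, and
\begin{equation}\label{ma}
\frac ma=\frac{(1+q^2)(n+1)}{1-q/t}\le\frac{2(n+1)}{1-q}\le2\sqrt\kappa\,(n+1).
\end{equation}

Let $\ell(k)\defeq\operatorname{dist}(k,B)\wedge n$, let $S$ be the diagonal matrix with entries $t^{\ell(k)}$, and set $w\defeq S^2$. A matrix with the properties assumed for the Hessians has the form $M=m+rN$, with $N$ symmetric and $\norm N\le1$. Write $N=N_-+N_0+N_+$, according to whether $\ell(j)-\ell(k)$ equals $-1$, $0$ or $1$ at the entry $(j,k)$. The three terms are the Fourier coefficients of $\theta\mapsto e^{\mathrm i\theta\ell}Ne^{-\mathrm i\theta\ell}$, so each has norm at most $1$. The value of this function at $\theta=\pi$ is $N'\defeq N_0-N_+-N_-$, so $\norm{N'}\le1$ as well.

Now $SNS^{-1}=t^{-1}N_-+N_0+tN_+$ has norm at most $1+2s$. Its symmetric part is $\frac{s+1}2N-\frac{s-1}2N'$, which has norm at most $s$. Hence
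\[
\pair{M\xi}\xi_w\ge a|\xi|_w^2,\qquad|M\xi|_w\le(m+r+2rs)|\xi|_w\le4m|\xi|_w.
\]
Thus $DV,DW\in\Mon_w(a)\cap\Coc_w(16m^2/a)$. Since $\ell=n$ on $A$ and $\ell=0$ on $B$, estimate \eqref{wlip} gives
\[
t^n|T^A(x)-T^A(\tilde x)|\le\frac{4m}a|x-\tilde x|.
\]
We conclude by \eqref{ma} and $8e<22$.
\end{proof}

\begin{rmk}
Both decay rates are optimal.

If $\beta$ is subexponential, let $H^{jk}\defeq\mathbf 1_{j=k}+\delta\beta^{j-k}$ with $\delta>0$ small, and take $V=\frac12|Hx|^2$ and $W=\frac12|y|^2$. Then \eqref{H} holds with a multiple of $\beta$, and $DT=H$.

For Theorem~\ref{thm:graph}, consider a cycle. Take $V=\frac\lambda2|x|^2$, and let $D^2W$ be the circulant matrix with symbol $m-r\cos\theta$. As the length of the cycle grows, the entries of $DT$ tend to the Fourier coefficients of $\sqrt\lambda\,(m-r\cos\theta)^{-1/2}$. The continuation of this function is singular at $e^{\mathrm i\theta}=q$, so its coefficients are not $O(\tilde q^{\,n})$ for any $\tilde q<q$.
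\end{rmk}

\begin{rmk}
Theorem~\ref{thm:loc}(a) and Theorem~\ref{thm:graph} remain true, with the same constants, if $\sum_kg_k(y^k)$ is added to $W$, where the $g_k\colon\R\to[0,\infty)$ are arbitrary convex functions. This allows, for instance, quartic self-interactions. If the $g_k'$ are Lipschitz, it suffices to note that the added gradient is monotone for every weight. The general case follows by Moreau approximation and Lemma~\ref{lem:brenier}(i).
\end{rmk}

Theorem~\ref{thm:loc}(c) reduces the estimation of $T^i$ to a problem of bounded dimension. For that problem we use an estimator in the spirit of \cite{PAC} and a stability argument of the kind found in \cite{MBNW}.

\begin{cor}\label{cor:stat}
Given $\lambda$, $\beta$ and $\delta\in(0,\frac12)$, there is $n$ with the following property. For every finite $I\subset\Z^d$ there is an estimator $\hat T$, based on $n$ independent samples from each of $\mu$ and $\nu$, such that
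\[
\max_{i\in I}\E\norm{\hat T^i-T^i}_{L^2(\mu)}\le\delta
\]
whenever $V,W$ satisfy \eqref{H}. If $\beta$ has finite support, one can take $n\le\exp(C|\log\delta|^{d+1})$, with $C$ depending only on $\lambda$ and $\beta$.
\end{cor}

\begin{proof}
Choose an integer $R$ with $\norm{\gamma_{>R}}_1\le\delta/2$. Given $i$, let $J\defeq\{j\in I:|j-i|\le R\}$, which has at most $m\defeq(2R+1)^d$ elements. By Theorem~\ref{thm:loc}(c), it is enough to estimate $T_J$ within $\delta/2$. By Remark~\ref{rmk:std}(ii) and \eqref{wlip}, both $T_J$ and its inverse lie in $\mathcal S_L$ for $L=\sqrt{\Lambda/\lambda}$.

Let $\hat\mu,\hat\nu$ be the empirical measures on $\R^J$, and let $h\in(0,1)$. From a countable dense subset of $\mathcal S_L$, pick the first $G$ that minimises $\dw(G_\#\hat\mu,\hat\nu)$ over $\mathcal S_L$ up to an error $h$. Comparing $G$ with $T_J$ gives
\[
\zeta\defeq\dw(G_\#\mu_J,\nu_J)\le2L\,\dw(\hat\mu,\mu_J)+2\,\dw(\hat\nu,\nu_J)+h.
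\]
With the samples fixed, take $X,X'\sim\mu_J$ such that $\norm{G(X)-T_J(X')}_{L^2}=\zeta$. Apply Lemma~\ref{lem:brenier}(ii) to $T_J$ and $X$ with $Y=T_J(X')$, and to $G$ and $X'$ with $Y=G(X)$. Adding the two inequalities,
\[
\begin{split}
\frac1{2L}\norm{T_J(X)-T_J(X')}_{L^2}^2&\le\E[(X'-X)\cdot(T_J(X')-G(X))]\\
&\le L\zeta\,\norm{T_J(X)-T_J(X')}_{L^2}.
\end{split}
\]
Hence $\norm{G-T_J}_{L^2(\mu_J)}\le(1+2L^2)\zeta$.

To bound $\E\zeta$, round each coordinate to the nearest point of the grid of mesh $h$ that is centred at its mean and extends to distance at most $h^{-1}$. The centred fourth moments are bounded in terms of $\lambda$, so the mean square rounding error is at most $Cmh^2$. The rounded vector takes at most $N\defeq(3h^{-2})^m$ values, in a set of diameter at most $2\sqrt m/h$. The expected total variation distance between its law and its empirical law is at most $\sqrt{N/n}$. Therefore
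\[
\E\,\dw(\hat\mu,\mu_J)\le C\sqrt m\,\bigl(h+h^{-1}(N/n)^{1/4}\bigr),
\]
and the same holds for $\nu$. Take $h\defeq\delta/(C'\sqrt m)$ with $C'$ large, $n\defeq\lceil h^{-8}N\rceil$ and $\hat T^i(x)\defeq G^i(x^J)$. If $\beta$ has finite support, we can choose $R\le C|\log\delta|$, which gives the stated bound on $n$.
\end{proof}

\section{Existence and uniqueness for the stationary Monge problem}\label{sec:monge}

Let $\mu,\nu$ be probability measures on $\R^{\Z^d}$ that are \emph{stationary}, that is, invariant under the shifts, and whose coordinates have finite second moments. The problem is to minimise $\E|X^0-Y^0|^2$ over all jointly stationary pairs with $X\sim\mu$ and $Y\sim\nu$. We begin with a criterion for optimality and uniqueness. For the sequence $\gamma$ of Theorem~\ref{thm:loc}, write
\[
\tau_i(J)\defeq\sum_{j\notin J}\gamma^{i-j},\qquad I_n\defeq\{-n,\dots,n\}^d.
\]

\begin{prop}\label{prop:uniq}
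Let $T$ be a measurable map that commutes with the shifts and pushes $\mu$ to $\nu$. Suppose that for every finite $J$ there is $T_J\in\mathcal S_L$, pushing $\mu_J$ to $\nu_J$, such that
\begin{equation}\label{approx}
\norm{T^i-T^i_J}_{L^2(\mu)}\le\tau_i(J)\qquad\forall\,i\in J.
\end{equation}
Then every stationary coupling $(X,Y)$ of $\mu$ and $\nu$ satisfies
\begin{equation}\label{gap}
\E|X^0-Y^0|^2\ge\E|X^0-T^0(X)|^2+L^{-1}\E|Y^0-T^0(X)|^2.
\end{equation}
In particular, the law of $(X,T(X))$ is the only optimal stationary coupling.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:brenier}(ii),
\[
\sum_{i\in J}\Bigl(\E|X^i-Y^i|^2-\E|X^i-T_J^i(X^J)|^2-L^{-1}\E|Y^i-T_J^i(X^J)|^2\Bigr)\ge0.
\]
All the variables here have uniformly bounded second moments. By \eqref{approx}, replacing $T^i_J(X^J)$ with $T^i(X)$ changes the $i$-th term by at most $C\tau_i(J)$. After this replacement the terms do not depend on $i$. Take $J=I_n$ and divide by $\#I_n$. The error tends to zero, because by dominated convergence
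\[
\frac1{\#I_n}\sum_{i\in I_n}\tau_i(I_n)=\sum_k\gamma^k\,\frac{\#\{i\in I_n:i-k\notin I_n\}}{\#I_n}\longrightarrow0.\qedhere
\]
\end{proof}

We construct $T$ on the separable Banach space
\[
\X\defeq\Bigl\{x\in\R^{\Z^d}:\ \norm x_\X\defeq\sum_k\gamma^k|x^k|<\infty\Bigr\},
\]
which carries every stationary measure with integrable coordinates. Self-control gives $\gamma^{i-j}\le c\gamma^j/\gamma^i$, so the shifts are bounded on $\X$.

\begin{defn}\label{def:gibbs}
A stationary measure $\mu$ with finite second moments is a \emph{$(\lambda,\beta)$-Gibbs field} if there is $F\colon\X\to\R^{\Z^d}$ with the following properties:
\begin{itemize}[leftmargin=2em]
\item $|F^i(x)-F^i(\tilde x)|\le\sum_j\beta^{i-j}|x^j-\tilde x^j|$ for all $i,x,\tilde x$;
\item for all finite $I$ and all $z\in\X$, the map $x^I\mapsto F^I(x^I,z^{I^c})$ is the gradient of a function $V_{I,z}$ with $D^2V_{I,z}\ge\lambda$;
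\item for $\mu$-a.e.\ $z$, the conditional law of $x^I$ given $x^{I^c}=z^{I^c}$ is $e^{-V_{I,z}}$.
\end{itemize}
\end{defn}

\begin{ex}
Consider the formal Hamiltonian
\[
\sum_iu(x^i)+\frac12\sum_{i\ne j}p^{i-j}v(x^i-x^j).
\]
Suppose that $u''\ge\lambda$ is bounded, that $v$ is even and convex with bounded second derivative, and that $p\ge0$ is even and summable. Its stationary Gibbs measures with finite second moments are $(\lambda,\beta)$-Gibbs fields for a suitable $\beta$, however large $p$ is.
\end{ex}

\begin{thm}\label{thm:monge}
Let $\mu,\nu$ be $(\lambda,\beta)$-Gibbs fields. There is a bi-Lipschitz bijection $T\colon\X\to\X$ that commutes with the shifts, pushes $\mu$ to $\nu$ and satisfies
\begin{equation}\label{inflip}
|T^i(x)-T^i(\tilde x)|\le\sum_j\gamma^{i-j}|x^j-\tilde x^j|\qquad\forall\,i\in\Z^d,\ x,\tilde x\in\X.
\end{equation}
Its inverse satisfies the same bound. Moreover, \eqref{approx} holds for the Brenier maps $T_J$ between the marginals, and \eqref{gap} holds with $L=\sqrt{\Lambda/\lambda}$. In particular, $T$ induces the unique optimal stationary coupling of $\mu$ and $\nu$.
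\end{thm}

\begin{proof}
Here $C$ may also depend on the second moments of $\mu$ and $\nu$.

\emph{Finite-volume measures.} The potentials $V_{I,z}$ satisfy \eqref{H}, and
\[
|D_kV_{I,z}-D_kV_{I,0}|\le f^k\defeq\sum_{l\notin I}\beta^{k-l}|z^l|\qquad(k\in I).
\]
Couple $e^{-V_{I,z}}$ and $e^{-V_{I,0}}$ by Lemma~\ref{lem:coupling}, and let $u^k$ be the $L^2$ norm of the difference of the $k$-th coordinates. For $w\in\mathcal W$, equality \eqref{coupling} and Proposition~\ref{prop:weights}(i) give $\frac\lambda2|u|_w^2\le|f|_w|u|_w$. By Proposition~\ref{prop:weights}(ii) and self-control,
\[
u^i\le C\sum_{l\notin I}\gamma^{i-l}|z^l|\qquad(i\in I).
\]
The coupling is measurable in $z\in\X$, so we can integrate it against $\mu$. Let $\mu_n$ be the law of the field that vanishes outside $I_n$ and has law $e^{-V_{I_n,0}}$ inside. Gluing the couplings, we obtain $X\sim\mu$ and $X_n\sim\mu_n$ on one probability space such that
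\begin{equation}\label{thermo}
\norm{X_n^i-X^i}_{L^2}\le C\tau_i(I_n)\qquad\forall\,i\in\Z^d.
\end{equation}
For $i\in I_n$ this follows from Minkowski's inequality, and for $i\notin I_n$ from $\tau_i(I_n)\ge\gamma^0$. The right-hand side is uniformly bounded and tends to zero for each $i$. The same construction applies to $\nu$ and gives measures $\nu_n$.

\emph{The limit map.} Let $T_n$ be the Brenier map between $\mu_n$ and $\nu_n$ on $\R^{I_n}$. View it as a map on $\X$ whose components outside $I_n$ vanish. By Theorem~\ref{thm:loc}(a) it satisfies \eqref{inflip}. In particular,
\[
|T_n^i(0)|\le\E|T_n^i(X_n)|+\sum_j\gamma^{i-j}\E|X_n^j|\le C.
\]
For each $i$, the functions $T_n^i$ are thus equi-Lipschitz on $\X$ and bounded at the origin. Along a subsequence, all of them converge pointwise on $\X$ to the components of a map $T$. This map satisfies \eqref{inflip}, and $T(0)$ is a bounded sequence. Since $\gamma\star\gamma\le c\gamma$, it takes values in $\X$ and
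\[
\norm{T(x)-T(\tilde x)}_\X\le c\,\norm{x-\tilde x}_\X.
\]
By \eqref{inflip}, \eqref{thermo} and dominated convergence, $T_n^i(X_n)\to T^i(X)$ in $L^2$. Hence $T$ pushes $\mu$ to $\nu$.

\emph{Local approximation.} Fix a finite $J$. For large $n$, let $T_{n,J}$ be the Brenier map between the marginals of $\mu_n$ and $\nu_n$ on $\R^J$. It lies in $\mathcal S_L$ by Remark~\ref{rmk:std}(ii) and \eqref{wlip}. Theorem~\ref{thm:loc}(c) gives
\[
\norm{T_n^i(X_n)-T_{n,J}^i(X_n^J)}_{L^2}\le\tau_i(J)\qquad(i\in J).
\]
The measure $\mu_J$ is a mixture of measures with positive densities, so Lemma~\ref{lem:brenier}(i) applies. It shows that $T_J\in\mathcal S_L$ and that $T_{n,J}(X_n^J)\to T_J(X^J)$ in $L^2$. This proves \eqref{approx}.

\emph{Equivariance and invertibility.} The measure $\mu$ has full support in $\X$. Indeed, given $x\in\X$ and $r>0$, Markov's inequality shows that $\sum_{k\notin I}\gamma^k|X^k-x^k|<r$ with positive probability when $I$ is large, and the conditional law of $X^I$ has a positive density. The same holds for $\nu$.

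By stationarity and uniqueness of Brenier maps, translating $J$ conjugates $T_J$ by the corresponding shift. Letting $J$ increase to $\Z^d$ in \eqref{approx}, we find that $T$ commutes with the shifts $\mu$-a.e., hence everywhere by continuity. Proposition~\ref{prop:uniq} now gives \eqref{gap} and uniqueness.

Finally, exchanging $\mu$ and $\nu$ yields a map $\bar T$ with the same properties. By uniqueness, $T$ and $\bar T$ induce the same coupling. So $\bar T\circ T$ is the identity $\mu$-a.e.\ and $T\circ\bar T$ is the identity $\nu$-a.e. By continuity and full support, both identities hold on all of $\X$.
\end{proof}

\begin{rmk}\label{rmk:last}
Uniform convexity cannot simply be omitted from Theorem~\ref{thm:monge}. If an interaction has two distinct stationary Gibbs measures, their average is a stationary Gibbs measure that is not ergodic. It is therefore not the image of an i.i.d.\ field under any map commuting with the shifts. Our argument does not decide whether convexity can be replaced by a high-temperature condition.
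\end{rmk}

\end{document}
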